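\documentclass{amsart}
\usepackage{amsmath,amssymb,enumitem}

\newtheorem{prop}{Proposition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem*{main}{Main Theorem}
\theoremstyle{remark}
\newtheorem{rmk}[prop]{Remark}

\newcommand{\Zb}{\mathbf{Z}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\rc}{\mathrm{rc}}
\newcommand{\dep}{\mathrm{dp}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Sub}{\mathrm{Sub}}
\newcommand{\inv}{^{-1}}
\setlist[enumerate]{label=(\roman*)}

\begin{document}

\title[Iterated residual closures]{On iterated residual closures and the ranks of elementary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Caprace, Kropholler, Reid and Wesolek proved that the residual closure of a commensurated subgroup $H$ is virtually normal in every group generated by finitely many cosets of $H$. We apply their theorem repeatedly, and show that the ordinal length of the resulting process has no countable bound, even among four-generator elementary amenable groups for which it terminates. It follows that every countable successor ordinal is the decomposition rank of an elementary totally disconnected locally compact group. This answers a question of Wesolek. All these ranks occur among closed subgroups of the automorphism group of the trivalent tree, and the elementary closed subgroups of that group do not form a Borel set.
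\end{abstract}

\maketitle
\tableofcontents

We prove one theorem about commensurated subgroups of abstract groups and draw from it several corollaries about totally disconnected locally compact groups. The principal corollary is that the decomposition rank of an elementary group can be an arbitrarily large countable ordinal. The theorem concerns a process that can be described without any topology. Let $H$ be a commensurated subgroup of a group $G$, and make the following two moves in alternation.
\begin{enumerate}
\item[$\mathbf{A.}$] Replace the ambient group by a subgroup generated by $H$ and finitely many further elements.
\item[$\mathbf{B.}$] Replace the ambient group by the residual closure of $H$, that is, by the intersection of the virtually normal subgroups that contain $H$.
\end{enumerate}
By the Main Theorem of Caprace, Kropholler, Reid and Wesolek \cite{CKRW}, move $\mathbf B$ always produces a subgroup that is normal up to finite index in the group supplied by move $\mathbf A$. We stop when $H$ has finite index.

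A familiar case is the lamplighter group $C_p\wr\Zb$, with $H$ the group of lamps at non-negative positions. The first round leads to the group of all lamps, and the second leads to $H$. In general, if the process stops however the choices in $\mathbf A$ are made, then its length is measured by an ordinal, which we call the \emph{depth}. We ask how large the depth can be.

The question comes from Wesolek's theory of \emph{elementary groups} \cite{Wes}, the second countable totally disconnected locally compact groups that can be assembled from profinite and discrete pieces. He attached to each of them a countable ordinal, its \emph{decomposition rank}, whose existence rests on a theorem of Caprace and Monod \cite[Corollary 4.1]{CM}, the topological precursor of the result just quoted. He asked whether this rank is unbounded below $\omega_1$. Reid and Wesolek \cite{RW} obtained compactly generated examples of infinite rank from infinitely iterated wreath products. Silva \cite{Silva} reached $\omega^\omega+1$, which is the largest value that we know to have been realized.

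The difficulty lies at limit ordinals. A sequence of groups of increasing rank has to be placed inside a single compactly generated group, and that group must still be elementary. Our way past it has a parallel in the proof in \cite{CKRW}, which is driven by the intersections $H\cap xHx\inv$ for generators $x$, and so takes no notice of generators that normalize $H$. We build a chain of groups, of length $\omega_1$, in each of which \emph{all generators but one} normalize $H$. This property survives unions. The normalizing generators, of which there are countably many, can then be traded for two.

Two classical constructions are involved: the wreath powers of P.~Hall \cite{Hall}, used in this subject in \cite{RW}, and the embedding technique of B.~H.~Neumann and H.~Neumann \cite{NN}. The analogous statements for the elementary amenable hierarchy of discrete groups are due to Olshanskii and Osin \cite{OO} and to Wesolek and Williams \cite{WW}.

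\section{The Main Theorem}

A subgroup $V$ of a group $J$ is \textbf{virtually normal} if some subgroup of finite index in $V$ is normal in $J$. For $H\le J$, the \textbf{residual closure} $\rc_J(H)$ is the intersection of the virtually normal subgroups of $J$ containing $H$. Following \cite{CKRW}, we write $\Nc(J,H)$ for the set of normal subgroups of $J$ that contain a finite index subgroup of $H$. For such a subgroup $N$ the product $NH$ is virtually normal, so
\begin{equation}\label{eq:upper}
\rc_J(H)\le NH\qquad\text{for all }N\in\Nc(J,H).
\end{equation}
By a \textbf{pair} $(G,H)$ we mean a group $G$ with a subgroup $H$ that is commensurate with all of its conjugates. We write $\Fc(G,H)$ for the set of subgroups generated by $H$ and finitely many elements of $G$. The following result is used throughout.

\begin{theorem}[{Caprace--Kropholler--Reid--Wesolek, \cite[Main Theorem]{CKRW}}]\label{thm:CKRW}
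Let $(G,H)$ be a pair and let $J\in\Fc(G,H)$. Then the normal core of $\rc_J(H)$ in $J$ has finite index in $\rc_J(H)$. In particular, this core belongs to $\Nc(J,H)$.
\end{theorem}

The \textbf{depth} $\dep(G,H)$ of a pair is defined by recursion. We say that $\dep(G,H)\le0$ if $[G:H]<\infty$. For an ordinal $\alpha>0$, we say that $\dep(G,H)\le\alpha$ if for each $J\in\Fc(G,H)$ there is $\beta<\alpha$ with $\dep(\rc_J(H),H)\le\beta$. If this holds for some $\alpha$, the pair is \textbf{well founded} and its depth is the least such $\alpha$. Otherwise its depth is $\infty$. When $H$ has infinite index we thus have
\begin{equation}\label{eq:depth}
\dep(G,H)=\sup_{J\in\Fc(G,H)}\bigl(\dep(\rc_J(H),H)+1\bigr).
\end{equation}

\begin{main}
Let $p$ be a prime and let $\alpha$ be a countable ordinal. There is an elementary amenable group $G=\langle a,t,f,\sigma\rangle$ with a commensurated subgroup $H$ such that:
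\begin{enumerate}
\item $\alpha\le\dep(G,H)<\omega_1$;
\item $H$ is a locally finite $p$-group with trivial normal core;
\item $a$ lies in $H$, both $f$ and $\sigma$ normalize $H$, and $tHt\inv$ is a subgroup of index $p$ in $H$.
\end{enumerate}
\end{main}

We first need to know how depth behaves under the usual operations on groups. The next five lemmas are abstract counterparts of properties of the decomposition rank found in \cite{Wes,RW}.

\begin{lem}\label{lem:basic}
Let $(G,H)$ be a pair.
\begin{enumerate}
\item If $H\le G_1\le G$, then $\dep(G_1,H)\le\dep(G,H)$.
\item If $G$ is a directed union of subgroups $G_i\ge H$ and each $(G_i,H)$ is well founded, then so is $(G,H)$.
\item If $N\in\Nc(G,H)$, then $\dep(G,H)\le\dep(NH,H)+1$.
\item If $G$ is countable and $(G,H)$ is well founded, then its depth is countable.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) holds because $\Fc(G_1,H)\subseteq\Fc(G,H)$. Each $J\in\Fc(G,H)$ lies in some $G_i$ in case (ii), and satisfies $\rc_J(H)\le NH$ in case (iii), so both parts follow from (i). Part (iv) follows by induction from \eqref{eq:depth}, since $\Fc(G,H)$ is countable.
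\end{proof}

For a subgroup $P$ and a subset $S$ of a group, put $P_S:=\bigcap_{s\in S}sPs\inv$.

\begin{lem}\label{lem:dense}
Let $(Q,P)$ be a pair and let $\phi\colon G\to Q$ be a homomorphism such that $Q=\phi(G)P_S$ for every finite $S\subseteq Q$. Put $H:=\phi\inv(P)$. Then $\dep(G,H)=\dep(Q,P)$.
\end{lem}

\begin{proof}
We may identify $G/H$ with $Q/P$. The hypothesis says that each element of $Q$ agrees with some element of $G$ on any prescribed finite subset of this set. The two groups therefore have the same blocks of imprimitivity, and $V\mapsto\phi\inv(V)$ is an isomorphism from the lattice of subgroups containing $P$ to the lattice of subgroups containing $H$. It preserves indices. It carries $\Fc(Q,P)$ onto $\Fc(G,H)$, since these subgroups correspond to the blocks generated by finite sets. Moreover, each map $\phi\inv(V)\to V$ again satisfies the hypothesis of the lemma.

For $P\le V\le J\le Q$, the group $V$ is virtually normal in $J$ exactly when it induces a finite permutation group on $J/V$. The permutation group induced by $\phi\inv(V)$ is dense in that induced by $V$ for the topology of pointwise convergence, so one is finite if and only if the other is. Hence residual closures correspond to each other, and the lemma follows by induction.
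\end{proof}

\begin{lem}\label{lem:section}
Let $(G,H)$ and $(Q,P)$ be pairs, let $S\le G$, and let $\pi\colon S\to Q$ be a homomorphism. Assume that $\pi(S)$ has finite index in $Q$ and that $\pi(S\cap H)$ is commensurate with $P$. Then $\dep(Q,P)\le\dep(G,H)$.
\end{lem}

\begin{proof}
We may assume that $\alpha:=\dep(G,H)$ is an ordinal, and use induction on it. The case $\alpha=0$ is clear. Let $\alpha>0$, take $J\in\Fc(Q,P)$, and put $C:=\rc_J(P)$.

Let $J_0$ be the intersection of $J$ with the normal core of $\pi(S)$ in $Q$. The group $J$ is generated by $P\cap J_0$ and a finite set. By Schreier's lemma, $J_0$ is generated by a finite set and finitely many conjugates of $P\cap J_0$. Each of these conjugates lies in $\pi(S)$ and is commensurate with $\pi(S\cap H)$. There is thus a finite set $X\subseteq S$ such that $S_1:=\langle S\cap H,X\rangle$ satisfies $J_0\le\pi(S_1)$.

Put $J^*:=\langle H,X\rangle$ and $C^*:=\rc_{J^*}(H)$, and let $N$ be the core of $C^*$ in $J^*$. By Theorem~\ref{thm:CKRW} we have $N\in\Nc(J^*,H)$. Hence $\pi(N\cap S_1)\cap J_0$ is normal in $J_0$ and contains a finite index subgroup of $P$. It has finitely many conjugates in $J$, and since $P$ is commensurated, their intersection $M$ belongs to $\Nc(J,P)$. By \eqref{eq:upper} we have $C\le MP$, so $M\cap C$ has finite index in $C$.

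Now let $S':=N\cap S_1\cap\pi\inv(C)$, a subgroup of $C^*$. Its image contains $M\cap C$, and $S'\cap H$ has finite index in $S\cap H$. The inductive hypothesis applied to $\pi\colon S'\to C$ gives $\dep(C,P)\le\dep(C^*,H)<\alpha$, as required.
\end{proof}

\begin{lem}\label{lem:cocompact}
Let $(G,H)$ be a pair and let $B$ be a normal subgroup with $G=BH$. Then $\dep(G,H)=\dep(B,B\cap H)$.
\end{lem}

\begin{proof}
Put $H_B:=B\cap H$. In view of Lemma~\ref{lem:section}, it suffices to show that $\dep(G,H)\le\alpha$ when $\alpha:=\dep(B,H_B)$ is an ordinal. We use induction, the case $\alpha=0$ being clear.

Let $\alpha>0$ and $J\in\Fc(G,H)$. Write $J=\langle H,Z\rangle$ with $Z\subseteq B$ finite and $1\in Z=Z\inv$. As $H$ is commensurated, $HZH=XH$ for a finite set $X$ of $H$-conjugates of elements of $Z$. Then $(XH)^n=X^nH$ for all $n\ge 1$, so $J=\langle X\rangle H$. Hence $B_1:=J\cap B=\langle X\rangle H_B$ belongs to $\Fc(B,H_B)$.

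The group $C:=\rc_{B_1}(H_B)$ is normalized by $H$, so its core $N$ in $B_1$ is normal in $J$. By Theorem~\ref{thm:CKRW}, the image of $H_B$ in $J/N$ is finite. For $x\in X$ and $h\in H\cap xHx\inv$ we have $hxh\inv\in xH_B$. It follows that $xN$ has only finitely many conjugates under $H$. Some normal subgroup $H_1$ of finite index in $H$ therefore centralizes $X$ modulo $N$, and then $NH_1\in\Nc(J,H)$. By \eqref{eq:upper} we obtain $\rc_J(H)\le CH$. Since $\dep(C,H_B)<\alpha$ and $C\cap H=H_B$, the inductive hypothesis gives $\dep(CH,H)<\alpha$.
\end{proof}

We write $B^{(Y)}$ for the direct sum of copies of $B$ indexed by a set $Y$.

\begin{lem}\label{lem:extension}
\begin{enumerate}
\item Let $(G,H)$ be a pair and let $B$ be normal in $G$. If $(B,B\cap H)$ and $(G/B,HB/B)$ are well founded, then so is $(G,H)$.
\item If $(B,H)$ is a well founded pair, then so is $(B^{(Y)},H^{(Y)})$ for every set $Y$.
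\end{enumerate}
\end{lem}

\begin{proof}
(i) We use induction on the depth of the quotient. If it is $0$, then $BH$ has finite index in $G$, and Lemmas~\ref{lem:section} and~\ref{lem:cocompact} apply. Otherwise, take $J\in\Fc(G,H)$ and let $G_1/B$ be the residual closure of $HB/B$ in $JB/B$. The preimage in $J$ of a virtually normal subgroup of $JB/B$ is virtually normal, so $\rc_J(H)\le G_1$. The pair $(G_1,H)$ is well founded by induction, and hence so is $(\rc_J(H),H)$.

(ii) For finite $Y$ this follows from (i). In general $B^{(Y)}$ is the directed union of the groups $B^{Y_0}H^{(Y)}$ with $Y_0\subseteq Y$ finite, and we apply Lemmas~\ref{lem:cocompact} and~\ref{lem:basic}(ii).
\end{proof}

Our chain of groups will be built from embeddings of a special kind. Let $(G,H)$ be a pair, and let $G$ and $H^*$ be subgroups of a group $G^*$. We say that $(G,H)$ is \textbf{tight} in $(G^*,H^*)$ if $G\cap H^*=H$ and $H^*=KH$ for some subgroup $K$ that is normalized by $G$.

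\begin{lem}\label{lem:tight}
\begin{enumerate}
\item Let $(G,H)$ be tight in $(G^*,H^*)$. Then $GH^*$ is a subgroup in which $H^*$ is commensurated, and $\dep(GH^*,H^*)=\dep(G,H)$. If $g\in G$ and $gHg\inv\le H$, then $gH^*g\inv\le H^*$, with the same index. In particular, $N_G(H)$ normalizes $H^*$.
\item Tightness is a transitive relation on pairs.
\item Let $(G_i,H_i)$ be a chain of well founded pairs, each tight in all later ones. Then $(\bigcup_i G_i,\bigcup_i H_i)$ is a well founded pair in which every $(G_i,H_i)$ is tight.
\end{enumerate}
\end{lem}

\begin{proof}
(i) We have $GH^*=KG$. The group $K\cap G$ is normal in $G$ and lies in $H$, and the isomorphism $KG/K\cong G/(K\cap G)$ takes $H^*/K$ to $H/(K\cap G)$. This gives all the assertions except the one about depth, which follows from Lemma~\ref{lem:dense}.

(ii) If $K$ and $K^*$ serve for two successive embeddings, then $K^*K$ serves for the composite.

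(iii) Let $G$ and $H$ be the two unions and fix $i$. Clearly $G_i\cap H=H_i$. Let $K$ be generated by all subgroups of $H$ that are normalized by $G_i$. Then $H_j\subseteq KH_i$ for all $j\ge i$, so $H=KH_i$. Thus $(G_i,H_i)$ is tight in $(G,H)$. By (i), the subgroup $H$ is commensurated and the pairs $(G_iH,H)$ are well founded. Now apply Lemma~\ref{lem:basic}(ii).
\end{proof}

The next lemma is the source of all increase in depth.

\begin{lem}\label{lem:wreath}
Let $(A,H_A)$ and $(B,H_B)$ be well founded pairs. Let $A$ act transitively on a set $Y$, and let $o\in Y$ be fixed by $H_A$. Put
\[
W:=B\wr_YA=B^{(Y)}\rtimes A,\qquad H_W:=H_B^{(Y)}\rtimes H_A,
\]
and identify $B$ with the summand indexed by $o$.
\begin{enumerate}
\item $(W,H_W)$ is a well founded pair in which $(A,H_A)$ and $(B,H_B)$ are tight.
\item Suppose that $H_A$ is the full stabilizer of $o$, and that $A$ has a finitely generated subgroup $L$ in which $L\cap H_A$ is not virtually normal. Then for every $J_B\in\Fc(B,H_B)$ there is $J\in\Fc(W,H_W)$ with
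\[
\dep(J,H_W)\ge\dep(J_B,H_B)+1.
\]
\end{enumerate}
\end{lem}

\begin{proof}
(i) For $A$ take $K=H_B^{(Y)}$. For $B$ take $K=H_B^{(Y\setminus\{o\})}\rtimes H_A$, which centralizes $B$. Since $A$ and $B$ generate $W$, Lemma~\ref{lem:tight}(i) shows that $H_W$ is commensurated. The pair is well founded by Lemma~\ref{lem:extension}.

(ii) Put $J:=\langle H_W,J_B,L\rangle$, and let $N$ be the core of $C:=\rc_J(H_W)$ in $J$. By Theorem~\ref{thm:CKRW}, the subgroup $N\cap H_W$ has finite index in $H_W$, so $N\cap L\in\Nc(L,L\cap H_A)$. As $L\cap H_A$ is not virtually normal in $L$, there is $r\in N\cap L$ with $r\notin H_A$, that is, with $ro\ne o$.

Thus $J_B$ and $rJ_Br\inv$ lie in different summands. Let
\[
S:=N\cap(J_B\times rJ_Br\inv),
\]
and let $\pi\colon S\to J_B$ be the first projection. Since $N$ is normal in $J$, it contains $b\cdot rb\inv r\inv$ for all $b\in J_B$. Hence $\pi$ is surjective. Also $S\cap H_W$ has finite index in $H_B\times rH_Br\inv$, so its image has finite index in $H_B$. Lemma~\ref{lem:section} gives $\dep(C,H_W)\ge\dep(J_B,H_B)$. Finally, $H_W$ has infinite index in $J$ because $L\cap H_A$ has infinite index in $L$, and the claim follows from \eqref{eq:depth}.
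\end{proof}

From now on we fix the prime $p$ and put
\[
L:=C_p\wr\Zb=\langle a,t\rangle,\qquad H_L:=\langle t^nat^{-n}\mid n\ge0\rangle,
\]
where $a$ generates $C_p$ and $t$ generates $\Zb$. The subgroup $tH_Lt\inv$ has index $p$ in $H_L$, so $(L,H_L)$ is a pair. It is well founded by two applications of Lemma~\ref{lem:basic}(iii). The group $H_L$ is infinite with trivial core, so it is not virtually normal.

Call a well founded pair $(G,H)$ \textbf{admissible} if the following conditions hold.
\begin{enumerate}[label=(\alph*)]
\item $G$ is countable and elementary amenable, and $H$ is a locally finite $p$-group with trivial core in $G$.
\item $L\le G$, and $(L,H_L)$ is tight in $(G,H)$.
\item $G$ is generated by $L$ and $N_G(H)$, and $H$ lies in the normal closure of $L$.
\end{enumerate}
The pair $(L,H_L)$ is admissible. We now give two ways to enlarge an admissible pair. The first restores finite generation at the cost of at most one unit of depth.

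\begin{prop}\label{prop:neumann}
Every admissible pair $(G,H)$ is tight in an admissible pair $(G^\circ,H^\circ)$ with the following property. There are $f,\sigma\in G^\circ$ normalizing $H^\circ$ such that $J:=\langle L,f,\sigma\rangle$ contains $H^\circ$, the core of $H^\circ$ in $J$ is trivial, and
\[
\dep(G,H)\le\dep(J,H^\circ)+1.
\]
\end{prop}

\begin{proof}
We work in the unrestricted wreath product $G^{\Zb}\rtimes\langle\sigma\rangle$, where $(\sigma\inv g\sigma)(i)=g(i+1)$, and identify $G$ with the factor indexed by $0$. List the elements of $N_G(H)$ as $u_1,u_2,\dots$. Define $f\in G^{\Zb}$ by $f(2^n)=u_n$ for $n\ge1$, and $f(i)=1$ for all other $i$. Put
\[
G^\circ:=\langle G,f,\sigma\rangle,\qquad H^\circ:=H^{(\Zb)}.
\]
Then $(G,H)$ is tight in $(G^\circ,H^\circ)$, and $f$ and $\sigma$ normalize $H^\circ$. Hence $H^\circ$ is commensurated. The normal subgroup $G^{(\Zb)}$ of $G^\circ$ contains $H^\circ$, so the pair is well founded by Lemmas~\ref{lem:extension}(ii) and~\ref{lem:basic}(iii).

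The set of powers of $2$ has finite intersection with each of its non-trivial translates. The conjugates of $f$ by powers of $\sigma$ therefore commute modulo $G^{(\Zb)}$. Thus $G^\circ/G^{(\Zb)}$ is metabelian, and $G^\circ$ is elementary amenable. The rest of (a) is clear, and (b) and (c) follow from Lemma~\ref{lem:tight} and the fact that $H^\circ$ is generated by conjugates of $H$.

The element $f_n:=\sigma^{-2^n}f\sigma^{2^n}$ of $J$ takes the value $u_n$ at $0$, so it acts on $G$ as conjugation by $u_n$. Hence $J\cap G$ is normalized by $N_G(H)$, and it contains $L$. By (c), it is a normal subgroup of $G$ containing $H$. Conjugating by powers of $\sigma$, we find that $H^\circ\le J$. By Lemmas~\ref{lem:basic}(iii) and~\ref{lem:section},
\[
\dep(G,H)\le\dep(J\cap G,H)+1\le\dep(J,H^\circ)+1.
\]
Finally, let $Z\le H^\circ$ be normal in $J$. Its projection to the coordinate $0$ is a subgroup of $H$ normalized by $L$ and by every $u_n$, so it is trivial. As $\sigma$ normalizes $Z$, the same holds in every coordinate.
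\end{proof}

The second construction gains two units of depth. To do so it introduces further copies of $L$, and the point is that they are all conjugate to the original one.

\begin{prop}\label{prop:tower}
Every admissible pair $(G,H)$ is tight in an admissible pair $(G^+,H^+)$ such that
\[
\dep(G^+,H^+)\ge\dep(J,H)+2\qquad\text{for all }J\in\Fc(G,H).
\]
\end{prop}

\begin{proof}
The group $G$ acts faithfully on $Y:=G/H$. Let $o$ be the trivial coset, and let $\Omega$ be the set of sequences $(y_i)_{i\in\Zb}$ in $Y$ with $y_i=o$ for all but finitely many $i$. A \emph{tail above $i$} is a sequence $v=(v_j)_{j>i}$ with the same finiteness property. For $g\in G$, let $g[i,v]$ be the permutation of $\Omega$ that applies $g$ to the $i$th coordinate of every sequence with tail $v$, and fixes all other sequences. Put
\[
W:=\langle G[i,v]\mid\text{all }i,v\rangle,\qquad H^+:=\langle H[i,v]\mid\text{all }i,v\rangle.
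\]
The shift $\theta$ of $\Omega$ normalizes both groups. Let $G^+:=\langle W,\theta\rangle$, and identify $G$ with $G[0,\mathbf o]$, where $\mathbf o$ denotes a constant tail.

For a finite interval $I\subset\Zb$, define $W_I$ and $H_I$ in the same way as $W$ and $H^+$, using only those $i$ that lie in $I$ and those $v$ that equal $o$ outside $I$. Then $W_I$ is the iterated permutational wreath product of $|I|$ copies of $G$. It acts transitively on $Y^I$, and $H_I$ fixes the constant sequence. The two ways of bracketing give
\[
W_{[m,n+1]}=W_{[m,n]}\wr_YG,\qquad W_{[m-1,n]}=G\wr_{Y^{[m,n]}}W_{[m,n]}.
\]
In the first, the subgroup $W_{[m,n]}$ is the summand indexed by $o$, and in the second it is the acting group. The same decompositions hold with $H$ in place of $G$. By Lemma~\ref{lem:wreath}(i) and induction, each $(W_I,H_I)$ is a well founded pair, and it is tight in the pair obtained by adding a point to either end of $I$. Lemma~\ref{lem:tight} now shows that $(W,H^+)$ is a well founded pair in which all the $(W_I,H_I)$ are tight, and $(G,H)$ is one of these. Since $\theta$ normalizes $H^+$ and $W$, the pair $(G^+,H^+)$ is well founded by Lemma~\ref{lem:basic}(iii).

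We check admissibility. The group $W$ is a union of iterated wreath products of copies of $G$, and $G^+/W$ is cyclic, so $G^+$ is countable and elementary amenable. Similarly $H^+$ is a locally finite $p$-group. It fixes a point of $\Omega$, on which $G^+$ acts faithfully and transitively, so its core is trivial. Condition (b) holds by transitivity of tightness.

The group generated by the $G[j,\mathbf o]$ with $j>i$ is transitive on tails above $i$, and so it conjugates $g[i,\mathbf o]$ to every $g[i,v]$. It follows that $G^+=\langle G,\theta\rangle$ and that $H^+$ is generated by conjugates of $H$. As $\theta$ and $N_G(H)$ normalize $H^+$, condition (c) holds.

Finally, let $J\in\Fc(G,H)$. Apply Lemma~\ref{lem:wreath}(ii) to $W_{[0,1]}=G\wr_YG$, and then to $W_{[0,2]}=W_{[0,1]}\wr_YG$, each time using the copy of $L$ in the acting group. This gives $\dep(W_{[0,2]},H_{[0,2]})\ge\dep(J,H)+2$, and Lemma~\ref{lem:section} completes the proof.
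\end{proof}

\begin{proof}[Proof of the Main Theorem]
We construct admissible pairs $(G_\beta,H_\beta)$ for $\beta<\omega_1$, each tight in all later ones, such that $\dep(G_\beta,H_\beta)\ge\beta$. We begin with $(G_0,H_0):=(L,H_L)$.

Given $(G_\beta,H_\beta)$, apply Proposition~\ref{prop:neumann} and then Proposition~\ref{prop:tower}, and call the result $(G_{\beta+1},H_{\beta+1})$. The group $J$ of Proposition~\ref{prop:neumann} is finitely generated and contains $H_\beta^\circ$, so it belongs to $\Fc(G_\beta^\circ,H_\beta^\circ)$. Therefore
\[
\dep(G_{\beta+1},H_{\beta+1})\ge\dep(J,H_\beta^\circ)+2\ge\dep(G_\beta,H_\beta)+1\ge\beta+1.
\]

At a countable limit ordinal $\lambda$, take unions. By Lemma~\ref{lem:tight}(iii), we obtain a well founded pair $(G_\lambda,H_\lambda)$ in which all earlier pairs are tight, and its depth is at least $\lambda$ by Lemma~\ref{lem:section}. The core of $H_\lambda$ meets each $G_\beta$ in a normal subgroup contained in $H_\beta$, so it is trivial. The rest of (a) and (b) is clear. Condition (c) holds because each $N_{G_\beta}(H_\beta)$ normalizes $H_\lambda$, by Lemma~\ref{lem:tight}(i). This completes the recursion.

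Now apply Proposition~\ref{prop:neumann} to $(G_{\alpha+1},H_{\alpha+1})$, and put $G:=\langle a,t,f,\sigma\rangle$ and $H:=H_{\alpha+1}^\circ$. Then $\alpha+1\le\dep(G,H)+1$. The pair $(G,H)$ is well founded of countable depth by Lemma~\ref{lem:basic}, which gives (i). Assertion (ii) is part of the proposition. So is (iii), except for the statement about $t$, which follows from (b) and Lemma~\ref{lem:tight}(i).
\end{proof}

\begin{rmk}
Little about the lamplighter group was used. If the requirements of amenability and $p$-torsion are dropped, then the recursion can start from any well founded pair $(L,H_L)$ in which $L$ is finitely generated and $H_L$ is infinite with trivial core. By Theorem~\ref{thm:CKRW}, such a subgroup is never equal to its residual closure. A single failure of separability is thus enough to produce depths beyond any countable bound.
\end{rmk}

\section{Applications to elementary groups}

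In the rest of the paper, topological groups are totally disconnected, locally compact and second countable. The class of \textbf{elementary groups} is the smallest class of such groups that contains the profinite and the discrete ones, and is closed under extensions and under countable increasing unions of open subgroups. The \textbf{discrete residual} $\Res(E)$ of a group $E$ is the intersection of its open normal subgroups.

\begin{theorem}[{Wesolek, \cite[\S\S3--4]{Wes}}]\label{thm:Wes}
Closed subgroups of elementary groups are elementary. To each elementary group $E$ there is attached a countable ordinal $\xi(E)$, its \textbf{decomposition rank}, such that $\xi(\{1\})=1$ and, for $E\neq\{1\}$,
\[
\xi(E)=\Bigl(\sup_O\xi(\Res(O))\Bigr)+1,
\]
where $O$ ranges over the compactly generated open subgroups of $E$. If $E\neq\{1\}$ is compactly generated, then $\xi(E)=\xi(\Res(E))+1$.
\end{theorem}

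In particular, the rank is always a successor ordinal, and the rank of a non-trivial compactly generated group has the form $\gamma+2$. We shall see that there is no other restriction.

A compact open subgroup $U$ of $E$ is commensurated, so $(E,U)$ is a pair. By Lemma~\ref{lem:section}, its depth does not depend on the choice of $U$.

\begin{prop}\label{prop:compare}
Let $U$ be a compact open subgroup of $E$. Then $E$ is elementary if and only if $(E,U)$ is well founded, and in that case $\dep(E,U)\le\xi(E)$.
\end{prop}

\begin{proof}
Suppose that $(E,U)$ is well founded, and argue by induction on its depth. If the depth is $0$, then $E$ is profinite. Otherwise, take $J\in\Fc(E,U)$ and let $N$ be the core of the open subgroup $\rc_J(U)$ in $J$. It is closed, and it has finite index in $\rc_J(U)$ by Theorem~\ref{thm:CKRW}, so it is open. By Lemma~\ref{lem:section}, the pair $(N,N\cap U)$ has smaller depth than $(E,U)$. Thus $N$ is elementary, and so is $J$ because $J/N$ is discrete. As $E$ is a countable increasing union of such subgroups $J$, it is elementary.

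Conversely, suppose that $E$ is elementary, and argue by induction on $\xi(E)$. We may assume that $E$ is non-trivial. Each $J\in\Fc(E,U)$ is a compactly generated open subgroup; put $R:=\Res(J)$. Since $U$ is compact, the intersection of the groups $NU$, over all open normal subgroups $N$ of $J$, is $RU$. Hence $\rc_J(U)\le RU$ by \eqref{eq:upper}. Lemma~\ref{lem:cocompact} and the inductive hypothesis give
\[
\dep(\rc_J(U),U)\le\dep(RU,U)=\dep(R,R\cap U)\le\xi(R)<\xi(E).
\]
Therefore $\dep(E,U)\le\xi(E)$.
\end{proof}

\begin{lem}\label{lem:values}
Let $E$ be elementary and let $1\le\beta<\xi(E)$. Then $E$ has a closed subgroup of rank $\beta+1$. If $\beta$ is a successor, this subgroup can be chosen to be compactly generated.
\end{lem}

\begin{proof}
Among the closed subgroups of rank greater than $\beta$, choose $K$ of least rank. For every compactly generated open subgroup $O$ of $K$ we have $\xi(\Res(O))<\xi(K)$, and so $\xi(\Res(O))\le\beta$. Hence the supremum of these ranks is exactly $\beta$, and $\xi(K)=\beta+1$. If $\beta$ is a successor, the supremum is attained at some non-trivial $O$, and then $\xi(O)=\beta+1$.
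\end{proof}

We can now answer Wesolek's question.

\begin{cor}\label{cor:ranks}
The decomposition ranks of elementary groups are exactly the countable successor ordinals. Those of non-trivial compactly generated elementary groups are exactly the ordinals $\gamma+2$ with $\gamma$ countable. For any prime $p$, the groups realizing these values can be chosen to be amenable and to have an open pro-$p$ subgroup.
\end{cor}

\begin{proof}
Given a countable ordinal $\alpha$, let $(G,H)$ be as in the Main Theorem. Let $E$ and $U$ be the closures of $G$ and $H$ in the symmetric group of the countable set $G/H$. Since $H$ is a $p$-group with finite orbits, $U$ is an open pro-$p$ subgroup of $E$. The group $E$ is compactly generated, and it is amenable because it has a dense amenable subgroup. Lemma~\ref{lem:dense} gives $\dep(E,U)=\dep(G,H)$. By Proposition~\ref{prop:compare}, the group $E$ is elementary and $\xi(E)\ge\alpha$. Amenability and the existence of an open pro-$p$ subgroup pass to closed subgroups, so Lemma~\ref{lem:values} completes the proof.
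\end{proof}

It follows that no elementary group is universal for the class, even in a weak sense.

\begin{cor}
Let $E_1,E_2,\dots$ be elementary groups. There is a compactly generated amenable elementary group that is not isomorphic to a Hausdorff quotient of a closed subgroup of any $E_n$.
\end{cor}

\begin{proof}
By Lemma~\ref{lem:section} and Proposition~\ref{prop:compare}, every such quotient has depth at most the countable ordinal $\sup_n\xi(E_n)$. The proof of Corollary~\ref{cor:ranks} provides a group of greater depth.
\end{proof}

\section{Applications to groups acting on trees}

The indices in part (iii) of the Main Theorem do not depend on $\alpha$. This allows us to realize all ranks inside one group. Let $T$ be the regular tree of degree $3$.

\begin{cor}\label{cor:tree}
For every countable ordinal $\alpha$ there is an elementary closed subgroup $E\le\Aut(T)$, acting cocompactly on $T$, such that
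\[
\xi(E)\ge\dep(E,E_v)\ge\alpha
\]
for every vertex $v$. Consequently, every countable successor ordinal is the rank of a closed subgroup of $\Aut(T)$.
\end{cor}

\begin{proof}
Take $(G,H)$ as in the Main Theorem with $p=2$. We define a graph $X$, with loops and multiple edges allowed, on the vertex set $G/H\times\{1,\dots,5\}$. For each coset $gH$ there are seven edges. Four of them join $(gH,i)$ to $(gH,j)$, for $(i,j)=(1,2),(2,3),(3,4),(3,5)$. The other three join
\[
(gH,2)\text{ to }(gt\inv H,1),\qquad (gH,4)\text{ to }(gfH,4),\qquad (gH,5)\text{ to }(g\sigma H,5).
\]
By part (iii) of the Main Theorem, the map $gH\mapsto gt\inv H$ is well defined and two-to-one onto $G/H$, while $gH\mapsto gfH$ and $gH\mapsto g\sigma H$ are bijections. Every vertex therefore has degree $3$. The graph is connected because $G=\langle H,t,f,\sigma\rangle$, and $G$ acts on it faithfully with finitely many orbits.

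Identify the universal cover of $X$ with $T$, and let $G'\le\Aut(T)$ consist of all lifts of elements of $G$. Let $H'$ be the stabilizer in $G'$ of a vertex $v$ above $(H,1)$; it is commensurated since $T$ is locally finite. The projection $G'\to G$ maps $H'$ isomorphically onto $H$. Its kernel $\Pi$ thus meets $H'$ trivially, and $\dep(\Pi,\{1\})\le1$. By Lemma~\ref{lem:extension}(i) the pair $(G',H')$ is well founded, and by Lemma~\ref{lem:section} its depth is at least $\alpha$.

Let $E$ be the closure of $G'$ in $\Aut(T)$. The first assertion follows from Lemma~\ref{lem:dense} and Proposition~\ref{prop:compare}, and the second from Lemma~\ref{lem:values}.
\end{proof}

\section{Applications to the Chabauty space}

The closed subgroups of a second countable locally compact group $E$ form a compact metrizable space $\Sub(E)$ in the Chabauty topology. Our last application shows that being elementary is not a Borel condition on this space. The argument follows the one used for elementary amenable groups in \cite{WW}.

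\begin{cor}
The set of elementary groups in $\Sub(\Aut(T))$ is coanalytic but not Borel.
\end{cor}

\begin{proof}
Fix a vertex $v$, and let $F$ be the free group on $x_1,x_2,\dots$. By the Kuratowski--Ryll-Nardzewski theorem \cite[Theorem 12.13]{Kechris}, there are Borel maps $d_n\colon\Sub(\Aut(T))\to\Aut(T)$ such that $(d_n(E))_{n\ge1}$ is a dense sequence in $E$, for every $E$. Let $H_E\le F$ be the preimage of $E_v$ under the homomorphism $x_n\mapsto d_n(E)$. Then $E\mapsto H_E$ is a Borel map to $\Sub(F)$, and $\dep(F,H_E)=\dep(E,E_v)$ by Lemma~\ref{lem:dense}.

Consider the Borel set of those $(G,H)\in\Sub(F)^2$ with $H\le G$ and $H$ commensurated in $F$. Write $(C,H)\prec(G,H)$ if $[G:H]=\infty$ and $C=\rc_J(H)$ for some $J\in\Fc(G,H)$. We claim that $\prec$ is Borel. If $V\ge H$ is virtually normal in $J$, then its core has finite index in $V$. The core thus equals $V_S$ for some finite $S\subseteq J$ containing $1$, and so it contains $H_S$. Together with \eqref{eq:upper}, this shows that
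\[
\rc_J(H)=\bigcap_S\,\langle jH_Sj\inv\mid j\in J\rangle\, H,
\]
where $S$ ranges over the finite subsets of $J$ containing $1$. Hence $\prec$ can be defined using quantifiers over countable sets only, and the claim follows.

By Proposition~\ref{prop:compare}, the group $E$ is elementary if and only if there is no infinite $\prec$-descending sequence starting at $(F,H_E)$. This condition is coanalytic. Suppose that it were Borel. Then the set $\mathcal A:=\{H_E\mid E\text{ elementary}\}$ would be analytic, and the restriction of $\prec$ to pairs with $H\in\mathcal A$ would be an analytic well founded relation. Such a relation has countable rank, by the boundedness theorem \cite[Theorem 31.1]{Kechris}. But by \eqref{eq:depth}, the rank of $(F,H_E)$ in this relation is $\dep(E,E_v)$, and these ordinals are unbounded below $\omega_1$ by Corollary~\ref{cor:tree}. This is a contradiction.
\end{proof}

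\end{document}
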